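\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}
\renewcommand{\labelenumi}{(\alph{enumi})}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fraku}{\mathfrak{u}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\opH}{H}
\newcommand{\Hbul}{\opH^\bullet}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title[Cohomology rings of infinitesimal Borel subgroups]{Cohomology rings of infinitesimal Borel subgroups \\ of $GL_n$ in every characteristic}
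\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $B$ be the group of invertible upper triangular $n\times n$ matrices over an algebraically closed field $k$ of characteristic $p>0$, and let $U$ be its unipotent radical. We determine the cohomology ring of the first Frobenius kernel $B_1$ for all $n$ and all $p$. It is generated by the entries of a strictly upper triangular matrix $b$ of classes of degree two, and the relations are generated by the entries of $b^p$. We also construct a linear free resolution of $\Hbul(U_1,k)$ over the polynomial ring on the first row of $b$, and we obtain a finite set of generators for $\Hbul(U_1,k)$ from functor cohomology.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}

Let $G$ be a simple algebraic group over an algebraically closed field $k$ of characteristic $p>0$, let $B$ be a Borel subgroup, and let $U$ be its unipotent radical, with Lie algebra $\fraku$. Calculations of cohomology for the Frobenius kernel $G_1$ usually start from $B_1$ and $U_1$. When $p$ is large compared with the Coxeter number $h$, the cohomology rings of these two groups are understood. For $p>h$, Friedlander and Parshall \cite{FP} and Andersen and Jantzen \cite{AJ} showed that $\Hbul(B_1,k)$ is the polynomial ring $S^\bullet(\fraku^*)^{(1)}$. For $p>2(h-1)$, Drupieski, Nakano and Ngo \cite{DNN} proved that the ring $\Hbul(U_1,k)$ is the tensor product of this polynomial ring with $\Hbul(\fraku,k)$. These results depend on Kostant's theorem for $\Hbul(\fraku,k)$ and on separating the weights $w\cdot0$ modulo $p$.

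Both tools fail for small primes, and the published results are then much weaker; see the survey \cite{Ben}. The spectrum of the cohomology ring is known up to homeomorphism \cite{SFB2}. There are calculations in small rank \cite{AJ} and in low degrees \cite{BNP,Wri}, and a conditional calculation for $G_1$ \cite[Chapter 7]{BNPP}. The problem also has a long history in topology. For $GL_n$ and $p=2$, the union over $n$ of the rings $\Hbul(U_1,k)$ is the $E_2$-term of the May spectral sequence for the Steenrod algebra. May \cite{May} conjectured generators for it in 1964, and Lin \cite{Lin} conjectured relations and tested them by machine for $n\le8$.

In this paper we compute the ring $\Hbul(B_1,k)$ for $GL_n$ with no restriction on $n$ or $p$. The answer has the same form for every prime.

\subsection{Main results}

From now on $G=GL_n$, and $V$ is its natural module. The universal class $e\in\Ext^2_G(V^{(1)},V^{(1)})$ of Friedlander and Suslin restricts to a strictly upper triangular matrix $b=(b_{ij})$ with entries in $\opH^2(B_1,k)$. It is known that $b^p=0$; see \cite{FS} and \cite[\S5]{SFB1}. Let $R=(R_{ij})$ be the generic strictly upper triangular matrix. Our main result, Theorem \ref{thm:main}, states that $R_{ij}\mapsto b_{ij}$ defines an isomorphism of graded algebras
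\[
k[R_{ij}:1\le i<j\le n]\big/(\text{entries of }R^p)\ \xrightarrow{\ \sim\ }\ \Hbul(B_1,k).
\]
No radical is taken. Thus $\Hbul(B_1,k)$ is the coordinate ring of the scheme $\{x\in\fraku:x^p=0\}$, and the homeomorphism of \cite{SFB2} is replaced by an exact description. For $p\ge n$ the ideal is zero, and one recovers the classical answer. For $p=2$, the theorem determines the part of May's $E_2$-term whose weights are divisible by two, and it confirms the conjectures of May and Lin on that part.

The proof gives two further results on $U_1$, again for all $n$ and $p$. In Section \ref{sec:generators} we show that $\Hbul(U_1,k)$ is generated over $\Hbul(B_1,k)$ by a finite family of classes restricted from the cohomology of strict polynomial functors (Theorem \ref{thm:generators}). In Section \ref{sec:row} we compare $U$ with the unitriangular group $U'$ of $V'=k^{n-1}$. Let $S$ be the polynomial ring on $b_{12},\dots,b_{1n}$. We prove that $\Hbul(U_1,k)$ is the direct sum of $S$-modules $H_{[0]},\dots,H_{[p-1]}$ with linear free resolutions
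\[
\cdots\to\Hbul(U_1',\Lambda^{a+2p}V')\otimes S\to\Hbul(U_1',\Lambda^{a+p}V')\otimes S\to\Hbul(U_1',\Lambda^{a}V')\otimes S\to H_{[a]}\to0
\]
(Theorem \ref{thm:resolution}). The main theorem follows in Section \ref{sec:ring} by identifying the first differential for $a=0$. We do not obtain a presentation of the whole ring $\Hbul(U_1,k)$, and we do not treat other root systems or quantum groups.

In place of Kostant's theorem we use a parity argument, set up in Section \ref{sec:parity}. Its formalism comes from Cline, Parshall and Scott \cite{CPS}. Lemmas \ref{lem:pieri} and \ref{lem:lift} are algebraic versions of arguments of Juteau, Mautner and Williamson for parity sheaves \cite{JMW1,JMW2}. The signs that occur are those of ribbon tableaux \cite{LLT}, which also appear in the Ext calculations of Cha{\l}upnik \cite{Cha}. The step that yields exactness of the resolution is Lemma \ref{lem:K}. It shows that successive syzygies are detected by Weyl modules with different numbers of rows.

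\subsection{Notation}

The prime $p=2$ is allowed throughout. Let $v_1,\dots,v_n$ be the standard basis of $V$. Let $T$, $B$, $B^-$ and $U$ be the groups of diagonal, upper triangular, lower triangular and upper unitriangular matrices. Let $X=\Z^n$ be the character group of $T$, with basis $\epsilon_1,\dots,\epsilon_n$. A weight also denotes the corresponding one-dimensional module. Put $\rho=(-1,-2,\dots,-n)$ and $w\cdot0=w\rho-\rho$ for $w\in S_n$. Let $w_0$ be the longest element of $S_n$, and put $\lambda^*=-w_0\lambda$. The number of \emph{rows} of a partition is its number of nonzero parts.

Unless the context says otherwise, a \emph{complex} is a bounded complex of finite-dimensional rational modules, regarded in the derived category. We write $M^{(1)}$ for the Frobenius twist, and $M^{(-1)}$ for the untwist of a module on which the Frobenius kernel acts trivially. Recall that $\Hbul(B_1,M)=\Hbul(U_1,M)^{T_1}$. Our general reference is \cite{Jan}.

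For dominant $\nu$, let $\nabla(\nu)=\ind_{B^-}^G\nu$ and $\Delta(\nu)=\nabla(\nu^*)^*$. For a complex $M$ of $G$-modules, put
\begin{equation}\label{eq:E}
E^i_\nu(M):=\Ext^i_G(\Delta(\nu),M)\cong\opH^i(B,M\otimes-\nu)\cong\opH^i(U,M)_\nu .
\end{equation}
The first isomorphism follows from Kempf's vanishing theorem. The space $E^i_\nu(\nabla(\lambda))$ is $k$ if $i=0$ and $\nu=\lambda$, and is zero otherwise \cite[II.4.13]{Jan}.

For a sequence $\beta$ of nonnegative integers, write $\Lambda^\beta=\Lambda^{\beta_1}\otimes\Lambda^{\beta_2}\otimes\cdots$. The tilting $G$-modules are the direct summands of direct sums of modules $\Lambda^\beta V\otimes\det^{-s}$ \cite[\S3]{Don1}. Every finite-dimensional module with a good filtration is a quotient of a tilting module \cite[A4.4]{Don2}.

Let $\calP$ be the category of strict polynomial functors. Let $I$ be the identity functor, and let $S_\lambda$ be the Schur functor with $S_\lambda(V)=\nabla(\lambda)$. For functors of degree at most $n$, evaluation on $V$ identifies $\Ext_\calP$ with $\Ext_G$ \cite[Corollary 3.13]{FS}. Ext groups between polynomial $G$-modules can be computed in the category of polynomial modules \cite[II.A]{Jan}.

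Let $M$ be a complex of polynomial $G$-modules, and let $r\le n$. The weight spaces $M_\mu$ with $\mu_{r+1}=\dots=\mu_n=0$ form a complex $M|_r$ of $GL_r$-modules. For a functor, this amounts to evaluation on $k^r$. The natural map is an isomorphism
\begin{equation}\label{eq:trunc}
E^i_\nu(M)\cong E^i_\nu(M|_r)\qquad\text{if the partition $\nu$ has at most $r$ rows.}
\end{equation}
Indeed, it suffices to check this for $M=\nabla(\lambda)$. In that case $M|_r$ is the module $\nabla(\lambda)$ for $GL_r$ if $\lambda$ has at most $r$ rows, and is zero otherwise.

\section{Parity for the cohomology of $U_1$}\label{sec:parity}

\subsection{Weight combinatorics}

The \emph{word} of $\mu\in X$ is the sequence $(\mu_1-1,\dots,\mu_n-n)$ of residues modulo $p$. We call $\lambda$ and $\mu$ \emph{linked} if their words are rearrangements of each other. There is then a unique permutation that carries the first word to the second and preserves the order of equal letters. Let $\eps(\lambda,\mu)\in\Z/2$ be its parity. These notions depend only on the classes of $\lambda$ and $\mu$ modulo $pX$, and
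\[
\eps(\lambda,\nu)=\eps(\lambda,\mu)+\eps(\mu,\nu).
\]
An interchange of two adjacent distinct letters contributes $1$. Neither linkage nor $\eps$ changes if we add one constant to all letters of both words, or attach the same letter to the beginning or to the end of both. In particular, for partitions they do not depend on the choice of $n$.

\begin{lemma}\label{lem:signs}
\begin{enumerate}
\item For $0\le a<p$, the partitions $0$ and $(p-a,1^a)$ are linked, with $\eps=a$.
\item For $a\ge0$, the partitions $(1^a)$ and $(1^{a+p})$ are linked, with $\eps=p-1$.
\item Let $\tau$ be a partition with at most $a$ rows that is linked to $0$. Then $\tau+(1^a)$ is linked to $(1^a)$, and $\eps((1^a),\tau+(1^a))=\eps(0,\tau)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), the letter in position $a+1$ moves to position $1$. In (b), the letter in position $a+p$ moves to position $a+1$. In both cases it passes only letters different from itself. For (c), take $n=a$ and add $1$ to every letter.
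\end{proof}

\subsection{Pure complexes}

Let $\lambda\in X$ and $d\in\Z/2$. Call a pair $(\mu,i)\in X\times\Z$ \emph{of type $(\lambda,d)$} if $\mu$ is linked to $\lambda$ and $i\equiv d+\eps(\lambda,\mu)$ modulo $2$. A complex $M$ of $G$-modules is \emph{pure of type $(\lambda,d)$} if $E^i_\nu(M)\neq0$ only for pairs $(\nu,i)$ of this type. For example, $\nabla(\lambda)$ is pure of type $(\lambda,0)$. Purity of a given type is preserved by extensions and by direct summands.

\begin{lemma}\label{lem:devissage}
A pure complex of type $(\lambda,d)$ is an iterated extension of complexes $\nabla(\nu)[-i]$ with $(\nu,i)$ of type $(\lambda,d)$.
\end{lemma}

\begin{proof}
Let $\pi$ be a finite set of dominant weights that is closed downward in the dominance order and contains all dominant weights of the cohomology modules $H^i(M)$. We use induction on $|\pi|$. If $\pi$ is empty, then $M=0$. Otherwise choose $\nu$ maximal in $\pi$. Then $E^i_\nu(M)=H^i(M)_\nu$ and $\Hom(M,\nabla(\nu)[-i])=(H^i(M)_\nu)^*$. Hence there is a morphism
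\[
M\longrightarrow\bigoplus_iE^i_\nu(M)\otimes\nabla(\nu)[-i]
\]
that is bijective on the $\nu$-weight spaces of cohomology, and therefore on $E^\bullet_\nu$. Its fiber $M'$ has $E^\bullet_\nu(M')=0$, and $E^\bullet_{\nu'}(M')=E^\bullet_{\nu'}(M)$ for $\nu'\ne\nu$. So $M'$ is pure of the same type, and its dominant weights lie in $\pi\setminus\{\nu\}$.
\end{proof}

\begin{lemma}\label{lem:pieri}
If $M$ is pure and $F$ is a tilting module, then $M\otimes F^{(1)}$ is pure of the same type as $M$.
\end{lemma}

\begin{proof}
Tensoring with a power of $\det^p$ preserves the type. By Lemma \ref{lem:devissage} and the description of tilting modules, it is enough to show that $\nabla(\lambda)\otimes(\Lambda^jV)^{(1)}$ is pure of type $(\lambda,0)$. By the tensor identity and Kempf's theorem, this module is $R\ind_{B^-}^G(\lambda\otimes(\Lambda^jV)^{(1)})$. It is therefore an iterated extension of the complexes $R\ind_{B^-}^G\kappa$, where $\kappa=\lambda+p\sum_{s\in J}\epsilon_s$ and $|J|=j$.

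The weight $\kappa$ has the same word as $\lambda$, and $z=\kappa+\rho$ satisfies
\begin{equation}\label{eq:close}
z_s-z_t>-p\qquad\text{for all }s<t.
\end{equation}
If $z$ is strictly decreasing, then $R\ind\kappa=\nabla(\kappa)$. If $z_s=z_{s+1}$ for some $s$, then $R\ind\kappa=0$ by \cite[II.5.4(a)]{Jan}. In the remaining case, $0<z_{s+1}-z_s<p$ for some $s$. Define $\kappa'$ by interchanging these two entries of $z$. Then $R^i\ind\kappa\cong R^{i-1}\ind\kappa'$ for all $i$ by \cite[II.5.4(d)]{Jan}. The two letters interchanged are distinct, and \eqref{eq:close} still holds for $\kappa'$.

Repeating this step, we find that $R\ind\kappa$ is either zero or of the form $\nabla(\nu)[-i]$ with $(\nu,i)$ of type $(\lambda,0)$.
\end{proof}

\begin{example}\label{ex:hooks}
Take $\lambda=0$, $j=1$ and $n\ge p$. The proof shows that $V^{(1)}$ is an iterated extension of the complexes $\nabla(p-a,1^a)[-a]$ for $0\le a<p$, each occurring once. Since $\Lambda^pV=\Delta(1^p)$, the space $\Ext^\bullet_\calP(\Lambda^p,I^{(1)})$ is one-dimensional and lies in degree $p-1$. By duality, the same holds for $\Ext^\bullet_\calP(I^{(1)},\Lambda^p)$.
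\end{example}

\subsection{From $G$ to $U_1$}

We call $\gamma\in X$ \emph{sufficiently dominant} if all differences $\gamma_j-\gamma_{j+1}$ exceed a bound that depends only on the data fixed beforehand.

\begin{lemma}\label{lem:approx}
Let $M$ be a complex of $B$-modules, let $i\in\Z$, and put $Q=\opH^i(B_1,M)^{(-1)}$. Let $\gamma$ be sufficiently dominant. Then for every tilting module $F$ there is an isomorphism, natural in $M$,
\[
\opH^i(B,M\otimes F^{(1)}\otimes-p\gamma)\cong\Hom_B(F^*,Q\otimes-\gamma).
\]
For a suitable $F$, the right-hand side contains a surjective homomorphism.
\end{lemma}

\begin{proof}
The modules $Q^t=\opH^t(B_1,M)^{(-1)}$ are finite-dimensional, and they vanish for $t\ll0$. So we may assume that all weights of $Q^t\otimes-\gamma$ are antidominant for $t\le i$. By Kempf's theorem, the higher derived inductions of $Q^t\otimes-\gamma$ from $B$ to $G$ then vanish. Moreover $I^t=\ind_B^G(Q^t\otimes-\gamma)$ has a good filtration, and it maps onto $Q^t\otimes-\gamma$.

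The spectral sequence of $B_1\lhd B$ therefore has, for $t\le i$,
\[
E_2^{s,t}=\opH^s(B,Q^t\otimes F\otimes-\gamma)=\opH^s(G,I^t\otimes F),
\]
and this vanishes for $s>0$. Thus the edge map in degree $i$ is an isomorphism. For the last assertion, choose a tilting module $F^*$ that maps onto $I^i$.
\end{proof}

\begin{proposition}\label{prop:parity}
Let $M$ be pure of type $(\lambda,d)$. If $\opH^i(U_1,M)_\mu\ne0$, then $(\mu,i)$ is of type $(\lambda,d)$.
\end{proposition}

\begin{proof}
We have $\opH^i(B_1,M\otimes-\mu)\neq0$. By Lemma \ref{lem:approx} and \eqref{eq:E}, there exist $\gamma$ with $\mu+p\gamma$ dominant and a tilting module $F$ such that $E^i_{\mu+p\gamma}(M\otimes F^{(1)})\ne0$. Now apply Lemma \ref{lem:pieri}.
\end{proof}

\section{Generators for the cohomology of $U_1$}\label{sec:generators}

\subsection{Two surjectivity lemmas}

\begin{lemma}\label{lem:criterion}
Let $f\colon M\to M'$ be a morphism of complexes of $B$-modules. Suppose that $f$ is surjective on $\opH^i(B,-\otimes(\Lambda^\delta V)^{(1)}\otimes-p\gamma)$ for all $\delta$ and all sufficiently dominant partitions $\gamma$. Then $f$ is surjective on $\opH^i(B_1,-)$.
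\end{lemma}

\begin{proof}
Fix $\gamma$ sufficiently dominant for both $M$ and $M'$. We may add any multiple of $(1^n)$ to $\gamma$, so the hypothesis extends from the modules $\Lambda^\delta V$ to all tilting modules. By Lemma \ref{lem:approx}, some surjection $F^*\to\opH^i(B_1,M')^{(-1)}\otimes-\gamma$ then factors through $\opH^i(B_1,M)^{(-1)}\otimes-\gamma$.
\end{proof}

\begin{lemma}\label{lem:lift}
Let $\kappa$ and $\gamma$ be dominant. Let $F$ be a tilting module whose weights are at most $\gamma$, with $\dim F_\gamma=1$. Put $Z=\Delta(\kappa)\otimes F^{(1)}$, and let $\iota\colon\Delta(\kappa+p\gamma)\to Z$ be nonzero. Then for every pure complex $Y$, the map
\[
\iota^*\colon\Ext^\bullet_G(Z,Y)\to\Ext^\bullet_G(\Delta(\kappa+p\gamma),Y)
\]
is surjective.
\end{lemma}

\begin{proof}
If the target is nonzero, then $Y$ is of type $(\kappa,d)$ for some $d$. The target then vanishes in degrees $i\not\equiv d$.

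Transpose duality interchanges $\Delta(\nu)$ and $\nabla(\nu)$ and fixes $F^{(1)}$. Hence $\Ext^i_G(Z,\nabla(\nu))\cong E^i_\nu(\nabla(\kappa)\otimes F^{(1)})$. By Lemma \ref{lem:pieri}, this vanishes unless $(\nu,i)$ is of type $(\kappa,0)$.

Let $Z'$ be the cone of $\iota$. Since $\kappa+p\gamma$ is the highest weight of $Z$, there is a map $Z\to\nabla(\kappa+p\gamma)$ whose composite with $\iota$ is nonzero. So the lemma holds when $Y$ is any $\nabla(\nu)$, and $\Ext^i_G(Z',\nabla(\nu))$ embeds in $\Ext^i_G(Z,\nabla(\nu))$. Lemma \ref{lem:devissage} now gives $\Ext^i_G(Z',Y)=0$ for $i\not\equiv d$. The connecting map $\Ext^i_G(\Delta(\kappa+p\gamma),Y)\to\Ext^{i+1}_G(Z',Y)$ is therefore zero for every $i$.
\end{proof}

\subsection{Classes from functor cohomology}

\begin{proposition}\label{prop:generation}
Let $\lambda$ be a partition of $pd$ with at most $n$ rows. Then $\Hbul(B_1,\nabla(\lambda))$ is spanned by the images of the maps
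\[
x_*\colon\Hbul(B_1,k)\otimes(\Lambda^\beta V)^{(1)}=\Hbul(B_1,(\Lambda^\beta V)^{(1)})\longrightarrow\Hbul(B_1,\nabla(\lambda)),
\]
where $|\beta|=d$ and $x\in\Ext^\bullet_\calP(\Lambda^{\beta(1)},S_\lambda)$.
\end{proposition}

\begin{proof}
Up to zero parts there are finitely many $\beta$, and each of these graded Ext spaces is finite-dimensional. Homogeneous bases of them define a morphism
\[
f\colon\bigoplus_x(\Lambda^\beta V)^{(1)}[-\deg x]\longrightarrow\nabla(\lambda).
\]
By Lemma \ref{lem:criterion} and \eqref{eq:E}, it suffices to show that $f$ is surjective on $E^\bullet_{p\gamma}(-\otimes(\Lambda^\delta V)^{(1)})$ for every partition $\gamma$ with at most $n$ rows and every $\delta$. We may assume that $|\gamma|=d+|\delta|$, since otherwise both spaces are zero. By \eqref{eq:trunc} we may enlarge $n$ so that $n\ge p|\gamma|$. We can then compute in $\calP$.

Let $\gamma'$ be the conjugate partition. The module $\Lambda^{\gamma'}V$ is tilting with highest weight $\gamma$, and $Y=S_\lambda\otimes\Lambda^{\delta(1)}$ is pure by Lemma \ref{lem:pieri}. By Lemma \ref{lem:lift} with $\kappa=0$, every class in $E^\bullet_{p\gamma}(Y)$ has the form $y\circ\iota$ with $y\in\Ext^\bullet_\calP(\Lambda^{\gamma'(1)},Y)$.

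There is a natural decomposition $\Lambda^{\gamma'}(W\oplus W')=\bigoplus_\beta\Lambda^\beta W\otimes\Lambda^{\gamma'-\beta}W'$. The sum--diagonal adjunction and the K\"unneth formula, as in \cite[Theorem 1.7]{FFSS}, give an isomorphism
\[
\bigoplus_{|\beta|=d}\Ext^\bullet_\calP(\Lambda^{\beta(1)},S_\lambda)\otimes\Ext^\bullet_\calP(\Lambda^{(\gamma'-\beta)(1)},\Lambda^{\delta(1)})\ \xrightarrow{\ \sim\ }\ \Ext^\bullet_\calP(\Lambda^{\gamma'(1)},Y).
\]
It sends $x\otimes x'$ to the tensor product of the two classes, precomposed with comultiplication. That class factors through $x\otimes1\colon\Lambda^{\beta(1)}\otimes\Lambda^{\delta(1)}\to Y[\deg x]$. Hence $y\circ\iota$ lies in the image of $f$.
\end{proof}

Let $\lambda$, $\beta$ and $x$ be as above, and let $u\in(\Lambda^\beta V)^{(1)}$. The vector $u$ is fixed by $U_1$. Applying $x$ to it, and then the projection $\nabla(\lambda)\to w_0\lambda$ onto the lowest weight space, gives a class $c(x,u)\in\Hbul(U_1,k)$. Call $\lambda$ \emph{restricted} if $\lambda_n<p$ and $\lambda_j-\lambda_{j+1}<p$ for all $j<n$.

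\begin{theorem}\label{thm:generators}
The classes $c(x,u)$ with $\lambda$ restricted generate $\Hbul(U_1,k)$ as a module over $\Hbul(B_1,k)$.
\end{theorem}

\begin{proof}
Each class in $X/pX$ contains $w_0\lambda$ for exactly one restricted partition $\lambda$. Thus the $T_1$-isotypic components of $\Hbul(U_1,k)$ are the spaces $\Hbul(B_1,w_0\lambda)$. The action of the center shows that such a space is zero unless $p$ divides $|\lambda|$. By Proposition \ref{prop:generation}, it remains to prove that $\nabla(\lambda)\to w_0\lambda$ is surjective on $\Hbul(B_1,-)$.

We apply Lemma \ref{lem:criterion} with $Y=(\Lambda^\delta V)^{(1)}$, which is pure. Since $\nabla(\lambda)=\Delta(\lambda^*)^*$ and $w_0\lambda=-\lambda^*$, the map to be examined is
\[
\Ext^\bullet_G(\Delta(\lambda^*)\otimes\Delta(p\gamma),Y)\longrightarrow\Ext^\bullet_G(\Delta(\lambda^*+p\gamma),Y).
\]
It is induced by the map $\Delta(\lambda^*+p\gamma)\to\Delta(\lambda^*)\otimes\Delta(p\gamma)$ that preserves highest weight vectors. Compose that map with a nonzero map $\Delta(p\gamma)\to(\Lambda^{\gamma'}V)^{(1)}$ in the second factor. The composite is the map $\iota$ of Lemma \ref{lem:lift} for $\kappa=\lambda^*$. As $\iota^*$ is surjective, so is the displayed map.
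\end{proof}

\section{Removing the first row}\label{sec:row}

\subsection{A filtration of the cochain algebra}\label{ss:filtration}

Assume that $n\ge2$. Let $V'$ be the span of $v_2,\dots,v_n$, and let $G'=GL(V')$, with subgroups $T'$, $B'$ and $U'$. Then $U=N\rtimes U'$, where $N$ is the vector group of unitriangular matrices whose off-diagonal entries lie in the first row. Let $C$ be the normalized Hochschild cochain algebra of $N_1$. The group $G'$ acts on $C$ by conjugation, and
\[
\Hbul(U_1,k)\cong\Hbul(U_1',C)
\]
as algebras. Write $C=\bigoplus_{m\ge0}C(m)$, where $C(m)$ is the sum of the weight spaces $\mu$ with $\mu_1=-m$. Then $C(m)$ is a complex of polynomial $G'$-modules of degree $m$, and it lies in cohomological degrees at most $m$.

Let $\calS^c$ denote the functor $S^{c(1)}$, and put $S=\bigoplus_c\calS^c(V')$, with generators in cohomological degree two. By \cite[I.4.27]{Jan}, the cohomology of $C$ is $S\otimes\Lambda^\bullet V'$ for odd $p$, and it is $S^\bullet V'$ for $p=2$. We define an increasing multiplicative filtration $\Fil_a$ on $C$, for $a\ge0$, with $\Fil_{-1}=0$.
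\begin{itemize}
\item For odd $p$, let $\Fil_aC(m)$ be the canonical truncation of $C(m)$ in degrees at most $a+2(m-a)/p$. This bound is additive in $(a,m)$ and strictly increasing in $a$.
\item For $p=2$, the cohomology of $C(m)$ lies in its top degree, so there is a quasi-isomorphism of algebras $C\to S^\bullet V'$. We replace $C$ by $S^\bullet V'$, and let $\Fil_aC$ be the submodule over the algebra of squares $S$ that is generated by the polynomials of degree at most $a$.
\end{itemize}
In both cases
\begin{equation}\label{eq:gr}
\gr_aC(m)\simeq\Lambda^aV'\otimes\calS^c(V')[-a-2c]\qquad\text{if }m=a+pc\text{ with }c\in\Z_{\ge0},
\end{equation}
and $\gr_aC(m)$ is acyclic otherwise. These quasi-isomorphisms are the projections onto the cohomology in the top degree, so they respect products. Hence $\Hbul(U_1',\Fil_0C)=\Hbul(U_1',k)\otimes S$ as an algebra, and $\Hbul(U_1',\gr_aC)=\Hbul(U_1',\Lambda^aV')\otimes S$ as a module over it. In particular there is an algebra homomorphism
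\begin{equation}\label{eq:product}
\Hbul(U_1',k)\otimes S\longrightarrow\Hbul(U_1,k),
\end{equation}
which is inflation on the first factor.

For $a\equiv m$ modulo $p$, put $K_a(m)=C(m)/\Fil_{a-1}C(m)$. If $a<p$, then $K_a(m)\simeq C(m)$. There are distinguished triangles
\begin{equation}\label{eq:triangle}
\gr_aC(m)\longrightarrow K_a(m)\longrightarrow K_{a+p}(m)\longrightarrow\gr_aC(m)[1].
\end{equation}

\subsection{Counting rows}

In this subsection $\nu$ is a partition with exactly $r$ rows. By \eqref{eq:trunc}, the groups $E^\bullet_\nu$ of a functor do not depend on the space on which it is evaluated, provided that space has dimension at least $r$. So we omit the space from the notation. Note also that the groups \eqref{eq:E} of a polynomial complex vanish at dominant weights that are not partitions.

\begin{lemma}\label{lem:rows}
We have $E^\bullet_\nu(\Lambda^a\otimes\calS^c)=0$ unless $a\le r\le a+p$. If $r=a$, then $E^i_\nu(\Lambda^a\otimes\calS^c)\cong E^i_{\nu-(1^a)}(\calS^c)$.
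\end{lemma}

\begin{proof}
Evaluate on $k^r$. The functor $\Lambda^a$ gives zero if $r<a$, and it gives the determinant if $r=a$.

By a theorem of Troesch \cite{Tro}, the functor $\calS^c$ has a finite right resolution by direct sums of functors $S^{a_1}\otimes\dots\otimes S^{a_p}$. The tensor product of such a functor with $\Lambda^a$ has a good filtration. By Pieri's rule, its factors are indexed by partitions with at most $a+p$ rows. This gives the vanishing for $r>a+p$.
\end{proof}

\begin{lemma}\label{lem:C}
Suppose $r\le n-1$. Choose $c$ with $pc-m\ge\nu_1$, and put $\hat\nu=(pc-m,\nu_1,\nu_2,\dots)$. Then $E^i_\nu(C(m))\cong E^i_{\hat\nu}(\calS^c)$. In particular, $E^\bullet_\nu(C(m))=0$ if $r\ge p$.
\end{lemma}

\begin{proof}
Consider the $B$-module $\mathcal O=k[v_2/v_1,\dots,v_n/v_1]$. It is the coordinate ring of the $U$-orbit of the first coordinate function in $V^*$, whose stabilizer is $U'$. Thus $\mathcal O\cong\ind_{U'}^Uk$ and $\mathcal O^{(1)}\cong\ind_{N_1U'}^Uk$, compatibly with $T$.

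The module $S^cV$ is a $B$-submodule of $v_1^c\mathcal O$, and every weight of the quotient has negative first coordinate. The weights of $k[U]$ have nonpositive first coordinate. By the Hochschild complex, the weight $\hat\nu$ therefore does not occur in the $U$-cohomology of the Frobenius twist of the quotient. Since $U/N_1U'$ is affine, Shapiro's lemma and \eqref{eq:E} give
\[
E^i_{\hat\nu}(\calS^c)\cong\opH^i(U,\mathcal O^{(1)})_{\hat\nu-pc\epsilon_1}\cong\opH^i(N_1\rtimes U',k)_{(-m,\nu)}\cong\opH^i(U',C(m))_\nu\cong E^i_\nu(C(m)).
\]
If $r\ge p$, then $\hat\nu$ has more than $p$ rows, and Lemma \ref{lem:rows} with $a=0$ applies.
\end{proof}

\begin{lemma}\label{lem:K}
Let $m=a+pc$ with $a\ge p$ and $c\ge0$, and suppose $r\le n-1$. Then $E^\bullet_\nu(K_a(m))=0$ unless $r=a$. If $r=a$, then
\[
E^i_\nu(K_a(m))\cong E^{i-a-2c}_{\nu-(1^a)}(\calS^c).
\]
\end{lemma}

\begin{proof}
The complex $K_a(m)$ is built from the pieces \eqref{eq:gr} with indices $a,a+p,\dots$. By Lemma \ref{lem:rows}, none of them contributes if $r<a$, and only the first contributes if $r=a$. This settles the case $r\le a$.

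Suppose $r>a$. The complex $\Fil_{a-1}C(m)$ is built from pieces with indices at most $a-p$. By Lemma \ref{lem:rows}, it is killed by $E^\bullet_\nu$. So is $C(m)$, by Lemma \ref{lem:C}. Hence so is the quotient $K_a(m)$.
\end{proof}

The next proof uses a theorem of Kumar, Lauritzen and Thomsen, which completes earlier work of Andersen and Jantzen. For $SL_r$ with $2\le r<p$ and a dominant weight $\mu$, the module $\opH^i((SL_r)_1,\nabla(\mu))^{(-1)}$ has a good filtration. It is zero unless $\mu=w\cdot0+p\sigma$ for some weight $\sigma$ and some $w\in S_r$ with $\ell(w)\equiv i$ modulo $2$. See \cite[Theorems 7 and 8]{KLT} and \cite{AJ}.

\begin{lemma}\label{lem:Spure}
In every rank, $\calS^c$ is pure of type $(0,0)$.
\end{lemma}

\begin{proof}
We use induction on $c$. Suppose $E^i_\nu(\calS^c)\ne0$. Then $|\nu|=pc$, and $r\le p$ by Lemma \ref{lem:rows}. If $r\le1$, then $i=0$ and $\nu\in pX$, as required.

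Let $2\le r<p$, and evaluate on $k^r$. For homogeneous modules of equal degree, Ext groups over $GL_r$ and over $SL_r$ agree. By the good filtration just recalled, the spectral sequence of $(SL_r)_1\lhd SL_r$ collapses, and
\[
E^i_\nu(\calS^c)\cong\bigl(\opH^i((SL_r)_1,\nabla(\nu^*))^{(-1)}\otimes S^c(k^r)\bigr)^{SL_r}.
\]
Hence $\nu\equiv w\cdot0+t(1^r)$ modulo $p\Z^r$, for some integer $t$ and some $w$ with $\ell(w)\equiv i$. Here we used that conjugation by $w_0$ preserves length. Summing coordinates gives $p\mid tr$, so $p\mid t$. The word of $0\in\Z^r$ has distinct letters. Therefore $\nu$ is linked to $0$ and $\eps(0,\nu)=\ell(w)\equiv i$.

Finally let $r=p$. Take $n>p$ and $m=pc$. By Lemma \ref{lem:C} we have $E^\bullet_\nu(C(m))=0$. The triangle \eqref{eq:triangle} for $a=0$ and Lemma \ref{lem:K} for $a=p$ then give
\[
E^i_\nu(\calS^c)\cong E^{i+2c-1}_\nu(K_p(m))\cong E^{i-(p-1)}_{\nu-(1^p)}(\calS^{c-1}).
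\]
By induction, $(\nu-(1^p),\,i-p+1)$ is of type $(0,0)$. By parts (b) and (c) of Lemma \ref{lem:signs}, so is $(\nu,i)$.
\end{proof}

\begin{proposition}\label{prop:Kpure}
Let $a\equiv m$ modulo $p$. If $a>n-1$ or $a>m$, then $K_a(m)$ is acyclic. Otherwise it is a pure complex of $G'$-modules of type $((1^a),a)$.
\end{proposition}

\begin{proof}
The first assertion follows from \eqref{eq:gr}. For $a\ge p$, the second follows from Lemmas \ref{lem:K}, \ref{lem:Spure} and \ref{lem:signs}(c).

Let $a<p$, so that $K_a(m)\simeq C(m)$, and suppose $E^i_\nu(C(m))\neq0$. By Lemmas \ref{lem:C} and \ref{lem:Spure}, the pair $(\hat\nu,i)$ is of type $(0,0)$. By Lemma \ref{lem:signs}(a), it is then of type $((p-a,1^a),a)$. The words of $\hat\nu$ and $(p-a,1^a)$ begin with the same letter, because $pc-m\equiv p-a$. Delete this letter and add $1$ to all the others. This shows that $(\nu,i)$ is of type $((1^a),a)$.
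\end{proof}

\subsection{The resolution}

For $0\le a<p$, let $H_{[a]}$ be the sum of the weight spaces $\mu$ of $\Hbul(U_1,k)$ with $\mu_1\equiv-a$ modulo $p$.

\begin{theorem}\label{thm:resolution}
For $0\le a<p$ there is a finite exact sequence of $T'$-equivariant modules over $\Hbul(U_1',k)\otimes S$,
\[
\cdots\xrightarrow{\partial}\Hbul(U_1',\Lambda^{a+p}V')\otimes S\xrightarrow{\partial}\Hbul(U_1',\Lambda^aV')\otimes S\longrightarrow H_{[a]}\longrightarrow0,
\]
whose $j$-th term is $\Hbul(U_1',\Lambda^{a+pj}V')\otimes S$. The maps $\partial$ raise the polynomial degree in $S$ by one. For $a=0$, the last map is \eqref{eq:product}.
\end{theorem}

\begin{proof}
Let $a'\equiv a$ and $m\equiv a$ modulo $p$, with $a'\ge0$. We claim that the map
\[
\Hbul(U_1',K_{a'}(m))\longrightarrow\Hbul(U_1',K_{a'+p}(m))
\]
is zero. We may assume that $K_{a'+p}(m)$ is not acyclic. By Proposition \ref{prop:Kpure}, the complex $K_{a'}(m)$ is pure of type $((1^{a'}),a')$, and $K_{a'+p}(m)$ is pure of type $((1^{a'+p}),a'+p)$. By Lemma \ref{lem:signs}(b), the second type is the same as $((1^{a'}),a'+1)$. By Proposition \ref{prop:parity}, the source and the target are therefore never both nonzero in the same degree and weight. This proves the claim.

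The triangles \eqref{eq:triangle} now give short exact sequences
\[
0\to\opH^{i-1}(U_1',K_{a'+p}(m))\to\opH^i(U_1',\gr_{a'}C(m))\to\opH^i(U_1',K_{a'}(m))\to0.
\]
Sum them over $m$, and splice them for $a'=a,a+p,\dots$. All the maps are linear over $\Hbul(U_1',\Fil_0C)$, because the filtration is multiplicative. Since $\partial$ preserves $m$ and lowers $a'$ by $p$, it raises the degree in $S$ by one.
\end{proof}

\begin{remark}
For $p\ge n$ each resolution has a single term, so $\Hbul(U_1,k)$ is free over $S$, in agreement with \cite{DNN}. In general its projective dimension over $S$ is at most $(n-1)/p$.
\end{remark}

\section{The ring structure of $\Hbul(B_1,k)$}\label{sec:ring}

\subsection{The universal class}

Let $e\in\Ext^2_\calP(I^{(1)},I^{(1)})$ be the class of the exact sequence
\begin{equation}\label{eq:e}
0\to I^{(1)}\to S^p\to\Gamma^p\to I^{(1)}\to0,
\end{equation}
in which $\Gamma^p$ is the divided power and the middle map is symmetrization. By \cite[Theorem 4.10]{FS},
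\begin{equation}\label{eq:FS}
\Ext^\bullet_\calP(I^{(1)},I^{(1)})=k[e]/(e^p).
\end{equation}
Evaluate $e$ on $V$ and restrict it to $B_1$, which acts trivially on $V^{(1)}$. The result is a matrix $b=(b_{ij})$ with entries in $\opH^2(B_1,k)$, and $e$ acts on $\Hbul(B_1,k)\otimes V^{(1)}$ by $v_j\mapsto\sum_ib_{ij}v_i$. Let $b'=(b'_{ij})_{2\le i,j\le n}$ be the corresponding matrix for $B_1'$.

\begin{lemma}\label{lem:b}
\begin{enumerate}
\item The matrix $b$ is strictly upper triangular and satisfies $b^p=0$. Its entries define a $B$-module map $\fraku^{*(1)}\to\opH^2(B_1,k)$.
\item For $i,j\ge2$, the class $b_{ij}$ is the inflation of $b'_{ij}$.
\item There is a nonzero scalar $\kappa$ such that, for every $j\ge2$, the class $b_{1j}$ restricts to $\kappa v_j\in V'^{(1)}\subseteq\opH^2(N_1,k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The class $b_{ij}$ has weight $p(\epsilon_j-\epsilon_i)$. This is not a weight of $\opH^2(U_1,k)$ when $i\ge j$. The rest of (a) follows from \eqref{eq:FS} and from the fact that $e$ is a class for $G$. Part (b) is the naturality of \eqref{eq:e} for the $B$-module map $V\to V/kv_1$.

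The map $v_j\mapsto b_{1j}|_{N_1}$ is $G'$-linear, and by weights its image lies in $V'^{(1)}$. So it is a scalar $\kappa$. To see that $\kappa\neq0$, restrict to the Frobenius kernel of the root subgroup for $\epsilon_1-\epsilon_2$. By naturality we may take $n=2$. The algebra of distributions is $k[t]/(t^p)$, with $tv_2=v_1$ and $tv_1=0$.

Over this algebra, $S^pV$ is the direct sum of $kv_2^p$ and a free module of rank one with socle $kv_1^p$. Dually, $\Gamma^pV$ is the direct sum of $kv_1^{(p)}$ and the free module generated by $v_2^{(p)}$. The $(1,2)$-entry of \eqref{eq:e} is thus an extension
\[
0\to k\to k[t]/(t^p)\to k[t]/(t^p)\to k\to0,
\]
and such an extension is nonzero in $\Ext^2$.
\end{proof}

\subsection{Generators and relations}

\begin{theorem}\label{thm:main}
Let $p$ be any prime and let $n\ge1$. Let $R$ be the generic strictly upper triangular $n\times n$ matrix, with its entries $R_{ij}\in\fraku^{*(1)}$ placed in degree two. Then $R_{ij}\mapsto b_{ij}$ induces an isomorphism of graded $B$-algebras
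\[
S^\bullet(\fraku^*)^{(1)}\big/\bigl((R^p)_{ij}:1\le i<j\le n\bigr)\ \cong\ \Hbul(B_1,k).
\]
\end{theorem}

\begin{proof}
The homomorphism exists and is $B$-equivariant by Lemma \ref{lem:b}(a). We prove that it is bijective by induction on $n$. For $n=1$ both sides are $k$. Let $n\ge2$, and put $A=\Hbul(B_1,k)$ and $A'=\Hbul(B_1',k)$. By induction, $A'$ is generated by the entries of $b'$, subject only to $b'^p=0$.

We have $A=(H_{[0]})^{T_1'}$. Taking $T_1'$-invariants in Theorem \ref{thm:resolution} for $a=0$ gives an exact sequence
\begin{equation}\label{eq:presentation}
\Hbul(B_1',\Lambda^pV')\otimes S\xrightarrow{\ \partial\ }A'\otimes S\xrightarrow{\ \phi\ }A\longrightarrow0,
\end{equation}
in which $\phi$ is an algebra homomorphism. Since $\phi$ is surjective, the weight space of $A$ in degree two and weight $p(\epsilon_j-\epsilon_1)$ is spanned by $\phi(v_j)$. The class $\phi(v_j)$ restricts to $v_j$ on $N_1$. So Lemma \ref{lem:b}(c) gives $b_{1j}=\kappa\,\phi(v_j)$ for all $j\geq2$. Identify $R_{1j}$ with $\kappa v_j$. By Lemma \ref{lem:b}(b), the map $\phi$ becomes
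\[
A'[R_{12},\dots,R_{1n}]\longrightarrow A,\qquad b'_{ij}\mapsto b_{ij},\quad R_{1j}\mapsto b_{1j}.
\]

The rows of $R^p$ after the first give the relations of $A'$. The first row gives the elements
\[
\theta_j=\sum_{i=2}^nR_{1i}\,(b'^{\,p-1})_{ij},\qquad 2\le j\le n.
\]
They lie in $\ker\phi$ because $b^p=0$. It remains to show that they generate $\ker\phi$. If $n-1<p$, then $\Lambda^pV'=0$ and $\ker\phi=0$. So assume that $n-1\ge p$.

The map $\partial$ in \eqref{eq:presentation} is $S$-linear. Hence $\ker\phi$ is generated by the image of $\Hbul(B_1',\Lambda^pV')\otimes1$. On this subspace $\partial$ comes from the triangle \eqref{eq:triangle} with $m=p$ and $a=0$. That triangle has the form
\[
V'^{(1)}[-2]\longrightarrow C(p)\longrightarrow\Lambda^pV'[-p]\xrightarrow{\ \eta\ }V'^{(1)}[-1],
\]
so $\partial$ is induced there by a class $\eta\in\Ext^{p-1}_{G'}(\Lambda^pV',V'^{(1)})$.

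Apply Proposition \ref{prop:generation} to $G'$ with $\lambda=(1^p)$ and $d=1$. By Example \ref{ex:hooks}, the space $\Ext^\bullet_\calP(I^{(1)},\Lambda^p)$ is spanned by a single class $\xi$, of degree $p-1$. Therefore
\[
\xi_*\colon A'\otimes V'^{(1)}\longrightarrow\Hbul(B_1',\Lambda^pV')
\]
is surjective, and $\eta_*$ has the same image as $(\eta\circ\xi)_*$.

The composite $\eta\circ\xi$ lies in $\Ext^{2p-2}_{G'}(V'^{(1)},V'^{(1)})$. Since $\dim V'\ge p$, this group can be computed in $\calP$. By \eqref{eq:FS}, it is spanned by $e^{p-1}$. Now $e^{p-1}$ acts on $A'\otimes V'^{(1)}$ by
\[
v_j\longmapsto\sum_i(b'^{\,p-1})_{ij}\,v_i=\kappa^{-1}\theta_j .
\]
Thus the image of $\eta_*$ lies in the $A'$-span of the $\theta_j$, and these elements generate $\ker\phi$.
\end{proof}

\subsection{Consequences and examples}

Although the relations have degree $p$, the ring has the same $T$-character as a polynomial ring.

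\begin{corollary}\label{cor:character}
The ring $\Hbul(B_1,k)$ is concentrated in even degrees, and the restriction map $\Hbul(G_1,k)\to\Hbul(B_1,k)$ is surjective. Moreover,
\[
\sum_{i\ge0}\ch\opH^i(B_1,k)=\prod_{\substack{1\le i<j\le n\\ j-i\not\equiv0\bmod p}}\frac{1}{1-e^{p(\epsilon_j-\epsilon_i)}} .
\]
\end{corollary}

\begin{proof}
The generators $b_{ij}$ have degree two and are restricted from $G_1$. This proves the first sentence. The left-hand side of the formula is therefore an Euler characteristic.

The normalized Hochschild complex of $U_1$ has finite-dimensional weight spaces, and its Euler characteristic is
\[
\frac1{\ch k[U_1]}=\prod_{i<j}\frac{1-e^{\epsilon_j-\epsilon_i}}{1-e^{p(\epsilon_j-\epsilon_i)}}
=\frac{\sum_{w\in S_n}(-1)^{\ell(w)}e^{w\cdot0}}{\prod_{i<j}(1-e^{p(\epsilon_j-\epsilon_i)})}.
\]
We must extract the terms with weight in $pX$. We have $w\cdot0\in pX$ if and only if $w$ preserves each residue class modulo $p$ in $\{1,\dots,n\}$. On one residue class, the entries of $\rho$ decrease in steps of $p$. By the Weyl denominator formula for each class, these $w$ contribute the product of the factors $1-e^{p(\epsilon_j-\epsilon_i)}$ with $i<j$ and $i\equiv j$. Cancel them against the denominator.
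\end{proof}

\begin{example}
If $n\le p$, then $R^p=0$ and $\Hbul(B_1,k)=S^\bullet(\fraku^*)^{(1)}$. If $n=p+1$, there is the single relation $b_{12}b_{23}\cdots b_{p,p+1}=0$. If $p=2$ and $n=4$, then
\[
\Hbul(B_1,k)=k[b_{ij}:1\le i<j\le4]\big/(b_{12}b_{23},\ b_{23}b_{34},\ b_{12}b_{24}+b_{13}b_{34}).
\]
\end{example}

\begin{remark}
If $p\nmid n$, then $B_1$ is the direct product of $(B\cap SL_n)_1$ and the central subgroup $\mu_p$. So Theorem \ref{thm:main} also holds for $SL_n$. If $p\mid n$, the ring for $SL_n$ is $\bigoplus_{s=0}^{p-1}\Hbul(B_1,\det^s)$, and Theorem \ref{thm:generators} supplies generators for the additional summands.
\end{remark}

\begin{remark}
Let $p=2$. Then $\Hbul(U_1,k)$ is the cohomology of May's differential algebra $k[h_{ij}:i<j]$ with $dh_{ij}=\sum_sh_{is}h_{sj}$; see \cite{May} and \cite[\S2]{Lin}. The classes $\beta_{ij}=[h_{ij}^2]$ satisfy $\sum_s\beta_{is}\beta_{sj}=0$, which is the first family in Lin's conjectural list of relations.

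The class $\beta_{ij}$ spans the same one-dimensional weight space of $\opH^2(B_1,k)$ as $b_{ij}$. Hence $R_{ij}\mapsto\beta_{ij}$ maps $k[R_{ij}]/(\text{entries of }R^2)$ onto $\Hbul(B_1,k)$. By Theorem \ref{thm:main}, the two rings have the same finite dimension in each degree, so this map is bijective. Now let $n$ tend to infinity. The part of May's $E_2$-term with weights divisible by two is generated by the classes $\beta_{ij}$, and Lin's first family is a complete set of relations among them.
\end{remark}

\begin{thebibliography}{BNPP}

\bibitem[AJ]{AJ}
H.~H. Andersen and J.~C. Jantzen, \emph{Cohomology of induced representations for algebraic groups}, Math. Ann. \textbf{269} (1984), 487--525.

\bibitem[Ben]{Ben}
C.~P. Bendel, \emph{Cohomology of algebraic groups, Lie algebras, and finite groups of Lie type}, arXiv:2209.01140.

\bibitem[BNPP]{BNPP}
C.~P. Bendel, D.~K. Nakano, B.~J. Parshall, and C.~Pillen, \emph{Cohomology for quantum groups via the geometry of the nullcone}, Mem. Amer. Math. Soc. \textbf{229} (2014), no.~1077.

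\bibitem[BNP]{BNP}
C.~P. Bendel, D.~K. Nakano, and C.~Pillen, \emph{Second cohomology groups for Frobenius kernels and related structures}, Adv. Math. \textbf{209} (2007), 162--197.

\bibitem[Cha]{Cha}
M.~Cha{\l}upnik, \emph{Extensions of Weyl and Schur functors}, Homology Homotopy Appl. \textbf{11} (2009), no.~2, 27--48.

\bibitem[CPS]{CPS}
E.~Cline, B.~Parshall, and L.~Scott, \emph{Abstract Kazhdan--Lusztig theories}, Tohoku Math. J. \textbf{45} (1993), 511--534.

\bibitem[Don1]{Don1}
S.~Donkin, \emph{On tilting modules for algebraic groups}, Math. Z. \textbf{212} (1993), 39--60.

\bibitem[Don2]{Don2}
S.~Donkin, \emph{The $q$-Schur algebra}, London Math. Soc. Lecture Note Ser., vol.~253, Cambridge University Press, 1998.

\bibitem[DNN]{DNN}
C.~M. Drupieski, D.~K. Nakano, and N.~V. Ngo, \emph{Cohomology for infinitesimal unipotent algebraic and quantum groups}, Transform. Groups \textbf{17} (2012), 393--416; arXiv:1007.3479.

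\bibitem[FFSS]{FFSS}
V.~Franjou, E.~M. Friedlander, A.~Scorichenko, and A.~Suslin, \emph{General linear and functor cohomology over finite fields}, Ann. of Math. \textbf{150} (1999), 663--728.

\bibitem[FP]{FP}
E.~M. Friedlander and B.~J. Parshall, \emph{Cohomology of Lie algebras and algebraic groups}, Amer. J. Math. \textbf{108} (1986), 235--253.

\bibitem[FS]{FS}
E.~M. Friedlander and A.~Suslin, \emph{Cohomology of finite group schemes over a field}, Invent. Math. \textbf{127} (1997), 209--270.

\bibitem[Jan]{Jan}
J.~C. Jantzen, \emph{Representations of algebraic groups}, second ed., Math. Surveys Monogr., vol.~107, American Mathematical Society, 2003.

\bibitem[JMW1]{JMW1}
D.~Juteau, C.~Mautner, and G.~Williamson, \emph{Parity sheaves}, J. Amer. Math. Soc. \textbf{27} (2014), 1169--1212.

\bibitem[JMW2]{JMW2}
D.~Juteau, C.~Mautner, and G.~Williamson, \emph{Parity sheaves and tilting modules}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016), 257--275.

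\bibitem[KLT]{KLT}
S.~Kumar, N.~Lauritzen, and J.~F. Thomsen, \emph{Frobenius splitting of cotangent bundles of flag varieties}, Invent. Math. \textbf{136} (1999), 603--621.

\bibitem[LLT]{LLT}
A.~Lascoux, B.~Leclerc, and J.-Y. Thibon, \emph{Ribbon tableaux, Hall--Littlewood functions, quantum affine algebras, and unipotent varieties}, J. Math. Phys. \textbf{38} (1997), 1041--1068.

\bibitem[Lin]{Lin}
W.~Lin, \emph{On the May spectral sequence at the prime 2}, arXiv:2010.14754.

\bibitem[May]{May}
J.~P. May, \emph{The cohomology of restricted Lie algebras and of Hopf algebras; application to the Steenrod algebra}, Ph.D. thesis, Princeton University, 1964.

\bibitem[SFB1]{SFB1}
A.~Suslin, E.~M. Friedlander, and C.~P. Bendel, \emph{Infinitesimal 1-parameter subgroups and cohomology}, J. Amer. Math. Soc. \textbf{10} (1997), 693--728.

\bibitem[SFB2]{SFB2}
A.~Suslin, E.~M. Friedlander, and C.~P. Bendel, \emph{Support varieties for infinitesimal group schemes}, J. Amer. Math. Soc. \textbf{10} (1997), 729--759.

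\bibitem[Tro]{Tro}
A.~Troesch, \emph{Une r\'esolution injective des puissances sym\'etriques tordues}, Ann. Inst. Fourier \textbf{55} (2005), 1587--1634.

\bibitem[Wri]{Wri}
C.~B. Wright, \emph{Second cohomology groups for algebraic groups and their Frobenius kernels}, J. Algebra \textbf{330} (2011), 60--75.

\end{thebibliography}

\end{document}
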